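\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\SW{\mathrm{SW}}
\def\Res{\mathrm{Res}}
\def\I{\mathrm{I}}
\def\II{\mathrm{II}}

\begin{document}

\title[Coupled monopoles]{Coupled monopoles and the Seiberg-Witten invariants of homotopy K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which functions on the nonzero classes of the K3 lattice are Seiberg-Witten invariants of a smooth manifold homeomorphic to the K3 surface. The decisive restriction is a Cauchy-Schwarz inequality for the basic classes of four-manifolds. It is proved by localization for a monopole map with two spinors and structure group $U(2)$.
\end{abstract}
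\maketitle

\section{Introduction}

Bauer and Furuta \cite{BF} turned the monopole map of a four-manifold into an equivariant stable cohomotopy class. One reward is that homotopy theory restricts the values of Seiberg-Witten invariants. It forces divisibility properties \cite{BF}, and it explains the theorem of Morgan and Szab\'o \cite{MS} that the invariant of the zero class on a homotopy K3 surface is odd. Such restrictions concern one $spin^c$-structure at a time. They do not say which sets of classes can carry nonzero invariants on the same manifold. For the K3 surface, the present article answers this question.

\begin{thm}\label{main}
Let $\Lambda$ be the K3 lattice and let $f:\Lambda\setminus\{0\}\to\Z$ have finite support. The following are equivalent.
\begin{enumerate}
\item There are a smooth manifold $X$ homeomorphic to the K3 surface and an isometry $H^2(X;\Z)\cong\Lambda$ such that, for one homology orientation, $\SW_X(c)=f(c)$ for all $c\neq0$.
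\item The function $f$ is even, and its support lies in $2I$ for a totally isotropic sublattice $I\subset\Lambda$.
\end{enumerate}
\end{thm}

Here a $spin^c$-structure is identified with its first Chern class $c$. The class is called basic if $\SW_X(c)\neq0$. By the parity theorem just quoted, \ref{main} lists the mod $2$ invariants of homotopy K3 surfaces completely. For $c^2=0$ the stable cohomotopy invariant lies in $\pi^2(\C P^1)\cong\Z$ and equals $\SW_X(c)$, so the theorem can equally be read as a statement about monopole maps.

The restriction on the support is a special case of a general inequality. Write $\chi$ and $\sigma$ for Euler characteristic and signature.

\begin{thm}\label{CS}
Let $X$ be a closed oriented smooth four-manifold with $H_1(X;\Z)=0$ and $b_+>1$. Suppose that no two basic classes differ by twice a class of square $-1$, as is the case if $X$ is spin. Then any two basic classes satisfy
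\[ |c\cdot c'|\le c^2=2\chi+3\sigma .\]
\end{thm}

Blowups show that the hypothesis on differences is needed. For symplectic manifolds, inequalities of this kind come from Taubes' pseudoholomorphic curves \cite{T1}. A general manifold has no such curves, and we compare $c$ and $c'$ in another way: the product of their two moduli spaces is exhibited as a fixed point set in a larger moduli space.

The principle is visible in a simple example. A circle acting semifreely on a closed oriented manifold of positive dimension cannot have exactly one fixed point. Removing a ball around that point and dividing by the action would make a complex projective space bound, together with its hyperplane class. Below, a violation of the inequality leads to a moduli space with exactly one homologically nontrivial fixed component, and to the same contradiction.

Localization on nonabelian monopole spaces goes back to Pidstrigach and Tyurin \cite{PT}, Okonek and Teleman \cite{OT}, and Feehan and Leness \cite{FL}. With one spinor, the fixed points are instantons and single monopoles. With the two spinors used here, the instantons disappear and the fixed points are pairs of monopoles, much as for the Quot schemes of surfaces in \cite{OP}. No gluing theory is needed, because our cohomology classes do not see where bubbles form. The equality $c^2=2\chi+3\sigma$ is the simple type condition, and is obtained on the way. For mod $2$ versions of it see \cite{KNY,Bar}.

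Earlier homotopy K3 surfaces were made by logarithmic transforms \cite{GM} and by knot surgery \cite{FS}. Performed along several tori, these operations multiply the invariant by polynomials in one variable. The examples for \ref{main} have arbitrary coefficients in three variables. They combine the skein argument of \cite{FS} with Levine's way of realizing Alexander polynomials \cite{L}.

The results have two limitations. They do not determine which odd values of $\SW_X(0)$ can accompany a given $f$; in our examples the invariants sum to $1$. Moreover, the method is rational. It says nothing about torsion stable cohomotopy classes, and it does not settle the $\frac{11}{8}$-conjecture, the main open problem in this circle of ideas (see \cite{HLSX}).

\section{Residues of torus actions}

Cohomology will be \v Cech cohomology with rational coefficients. The subscript $c$ denotes compact supports, and equivariant groups are defined by the Borel construction. Let $T=(S^1\times S^1)/\{\pm1\}$. The characters
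\[\lambda=z_1z_2,\qquad m=z_1/z_2\]
identify $T$ with a product of two circles. The same letters denote their classes in $H^2(BT)$. Put $C_\I=\ker\lambda$ and $C_\II=\ker m$.

Let $U$ be a locally compact metrizable $T$-space and $\Sigma$ a closed invariant subset, outside of which the action is free. Suppose $Q=(U\setminus\Sigma)/T$ contains an oriented $\nu$-manifold $Q_0$ as an open subset. Suppose also that $Q\setminus Q_0$ is a finite union of locally closed manifolds of dimension at most $\nu-2$. Then $H^\nu_c(Q_0)\to H^\nu_c(Q)$ is an isomorphism. For an invariant, open and closed subset $V\subset\Sigma$, the connecting homomorphism and integration define a \emph{residue}
\[\Res_V:H^{\nu-1}_{T,c}(V)\to H^\nu_{T,c}(U\setminus\Sigma)=H^\nu_c(Q)\cong H^\nu_c(Q_0)\to\Q.\]

\begin{lem}\label{sum}
If $\Sigma$ is a finite disjoint union of closed invariant sets $V_i$, then $\sum_i\Res_{V_i}(\alpha|_{V_i})=0$ for every $\alpha\in H^{\nu-1}_{T,c}(U)$.
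\end{lem}

\begin{proof}
This is exactness of the cohomology sequence of $(U,\Sigma)$.
\end{proof}

Only one kind of residue will have to be computed. Let $D$ be an open disc with trivial action and $B\subset\C^{j+n}$ a ball, where $n\ge1$. Let $C_\I$ act on complex vector spaces through $m$. Let $\kappa:D\times B\to\C^j$ be smooth, equivariant, and transverse to zero outside $D\times0$.

\begin{lem}\label{local}
Suppose an open subset of $U$ has the form $T\times_{C_\I}\kappa^{-1}(0)$, with $D\times0$ corresponding to $\Sigma$ and the rest lying over $Q_0$. Let $p\in H_c^{\dim D}(D)$ be the class of a point. Then the residue of $p\,m^{n-1}$ is $\pm1$. The sign depends only on how the orientation of $Q_0$ compares with the one given by $D$ and the complex structures.
\end{lem}

\begin{proof}
Extend the class using a cutoff function of the norm on $B$. By Stokes' theorem, the residue is the integral of $p\,m^{n-1}$ over the quotient by $C_\I$ of a regular level of this norm in $\kappa^{-1}(0)$. That quotient is the zero set of a transverse section of $\mathcal O(1)^{\oplus j}$ over $D\times\C P^{j+n-1}$. The integral therefore equals that of $p\,m^{j+n-1}$ over $D\times\C P^{j+n-1}$, up to the stated sign.
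\end{proof}

\section{The coupled monopole map}

Let $X$ be a closed oriented Riemannian four-manifold with $H_1(X;\Z)=0$ and $b=b_+>1$. The expected dimension of the moduli space of a class $x$ is $d(x)=(x^2-2\chi-3\sigma)/4$. It is even and nonnegative if $x$ is basic.

Fix basic classes $c,c'$ and a class $e\in H^2(X;\Z)$, and put $\delta=(c-c')/2$. Let $W^\pm$ be the spinor bundles of $c'$, and let $J$ be a line bundle with first Chern class $\delta-e$. Fix connections on both. For an integer $\ell\ge0$, called the \emph{level}, let $E$ be the Hermitian bundle of rank two with $c_1(E)=e$ and $c_2(E)=-\ell$. Fix a connection on its determinant, the same at all levels. Write $E_1=J\otimes E$ and $E_2=E$.

A configuration $z=(A,a,\Phi_1,\Phi_2)$ consists of a connection $A$ on $E$ with the given determinant, a coclosed imaginary one-form $a$, and spinors $\Phi_i\in\Gamma(W^+\otimes E_i)$. We use the connection $A$ on $E_1$ and $A+a$ on $E_2$. The gauge group $\mathcal G=\Gamma(SU(E))$ acts on configurations. The torus $T$ acts on the quotient by multiplying $\Phi_i$ by $z_i$. We work with $L^2_k$-completions for a large $k$.

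Clifford multiplication identifies $\Lambda^+\otimes\mathfrak u(E)$ with $\mathrm{Herm}_0(W^+)\otimes\mathrm{Herm}(E)$. Let $q_0(\Phi)$ and $q_1(\Phi)$ be the components of $\Phi\Phi^*$ in this space which are trace free and scalar on $E$, respectively. Fix a harmonic imaginary self-dual form $\omega\ne0$ and a number $r>0$. With $F_A$ the trace free part of the curvature, the \emph{coupled monopole map} is
\[
\mu(z)=\big(D_A\Phi_1,\ D_{A+a}\Phi_2,\ F_A^+-q_0(\Phi_1)-q_0(\Phi_2),\ d^+a-q_1(\Phi_2)+r\omega\big).
\]
Its last two components together form a section of $\Lambda^+\otimes\mathfrak u(E)$. In this notation, $D^*D$ differs from $\nabla^*\nabla+F_A^+$ on the first spinor, and from $\nabla^*\nabla+F_A^++d^+a$ on the second, by a fixed bounded endomorphism.

The two spinors enter asymmetrically, and this is what makes the map proper.

\begin{lem}\label{algebra}
There is an $\varepsilon>0$ such that, pointwise, $|q_0(\Phi_2)|^2\ge\varepsilon|\Phi_2|^4$ and
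\[|q_0(\Phi_1)+q_0(\Phi_2)|^2+|q_1(\Phi_2)|^2\ge\varepsilon\,(|\Phi_1|^2+|\Phi_2|^2)^2 .\]
\end{lem}

\begin{proof}
A vector in $\C^2\otimes\C^2$ has singular values $s,t\ge0$. In suitable oriented bases of Pauli matrices, $q_0$ is a positive multiple of the matrix $\mathrm{diag}(2st,-2st,s^2+t^2)$, and $q_1$ is a nonzero multiple of $s^2-t^2$. This gives the first estimate and shows $\det q_0\le0$. If $q_1(\Phi_2)=0$ and $\Phi_2\ne0$, then $\det(-q_0(\Phi_2))>0$, so $-q_0(\Phi_2)\neq q_0(\Phi_1)$. Hence the left hand side of the second estimate vanishes only at the origin. It is homogeneous of degree four.
\end{proof}

\begin{lem}\label{nonzero}
For large $r$, at no level does $\mu$ have a zero with $\Phi_1\equiv0$ or $\Phi_2\equiv0$.
\end{lem}

\begin{proof}
As $d^+a$ is $L^2$-orthogonal to $\omega$, a zero of $\mu$ satisfies $r\|\omega\|^2=(q_1(\Phi_2),\omega)$. So $\|\Phi_2\|^2_{L^2}$ is at least a fixed positive multiple of $r$. For the same reason $(d^+a,q_1(\Phi_2))=\|d^+a\|^2$. If $\Phi_1\equiv0$, the Weitzenb\"ock formula now gives $\varepsilon\|\Phi_2\|_{L^4}^4\le C\|\Phi_2\|^2_{L^2}$, with $C$ independent of $r$ and $\ell$. This is impossible for large $r$.
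\end{proof}

Fix such an $r$, avoiding a countable set specified in \ref{product}. From now on, both spinors of a configuration are assumed not to vanish identically. Then $\mathcal G$ acts freely. If the gauge class of $z$ has nontrivial isotropy in $T$, there is a parallel gauge transformation $g\ne\pm1$ having both spinors as eigenvectors. So $E=L\oplus L'$ splits into parallel line bundles, and there are two types:
\begin{itemize}
\item[I.] The spinor $\Phi_1$ takes values in $L$ and $\Phi_2$ in $L'$. The isotropy is $C_\I$.
\item[II.] Both spinors take values in $L$. The isotropy is $C_\II$.
\end{itemize}
Such configurations will be called \emph{split}, and all others \emph{free}. A \emph{splitting} is a type together with the class of $L$. The spinors of a split configuration belong to two $spin^c$-structures $x,y$. In type I, with $c_1(L')=-\xi$, one finds
\begin{equation}\label{typeI}
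x=c+2\xi,\qquad y=c'-2\xi,\qquad \ell=\xi^2+e\cdot\xi .
\end{equation}
In type II one has $x-y=2(\delta-e)$.

We need a supply of perturbations which are insensitive to bubbling. Put $\hat\Phi_i=\Phi_i/\sqrt{1+|\Phi_i|^2}$, and let $G_i=(1+\nabla^*\nabla)^{-1}$ act on sections of $E_i$. A \emph{field of type $i$} is a rule assigning a section of $E_i$ to each configuration, at every level. The basic fields are the contractions of $\hat\Phi_i$ with fixed smooth sections of $(W^+)^*$. All others arise from these by finitely many of the following operations:
\begin{itemize}
\item addition, and multiplication by a fixed smooth complex function;
\item application of $G_i$;
\item application of an endomorphism $uv^*$ of $E$, where $u,v$ are fields of equal type.
\end{itemize}
A \emph{term} is $\|\hat\Phi_1\|_{L^2}^2\|\hat\Phi_2\|_{L^2}^2$ times a finite sum of rules
\[\psi\otimes u,\qquad \theta\otimes i(uv^*+vu^*),\qquad\theta\otimes i\cdot\mathrm{id}_E,\]
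with $\psi\in\Gamma(W^-)$ and $\theta\in\Omega^+(X)$ fixed. Terms are smooth equivariant maps to the target of $\mu$. They are as regular as the configuration, so they do not affect the Fredholm property. Kato's inequality gives $\sup|G_iu|\le\sup|u|$. Hence each term is bounded in the supremum norm, uniformly over all configurations and levels.

A \emph{free term} is a term multiplied by $\|[h,h']\|^2_{L^2}$, where $h,h'$ are endomorphisms of the form $uv^*$. Free terms vanish at split configurations.

\begin{lem}\label{span}
At a smooth free configuration, the values of free terms span an $L^2$-dense subspace of the target of $\mu$. At a smooth split configuration, the values of terms are dense in the sections of the subbundle fixed by the isotropy, and they span this subbundle at every point.
\end{lem}

\begin{proof}
The $L^2$-closure of the fields of type $i$ is invariant under multiplication by functions and under the selfadjoint operator $G_i$. The orthogonal projection onto it commutes with functions, so it is a bundle projection. It also commutes with $\nabla^*\nabla$, hence with the commutators $[\nabla^*\nabla,f]$ for functions $f$, and so it is parallel. The closure is thus $L^2(E_i')$ for a nonzero parallel subbundle $E_i'$. Since $G_i^2$ maps $L^2(E_i')$ onto $L^2_4(E_i')\subset C^0$, the fields span $E_i'$ at every point.

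Regard $E_1',E_2'$ as subbundles of $E$. Each is invariant under the endomorphisms of the other, extended by zero. So either both are all of $E$, or they are equal or orthogonal lines. The latter cases are exactly the split ones. In the former, some $[h,h']$ is nonzero. Both claims follow.
\end{proof}

Let $\mathcal P$ be a Banach space of series in a countable dense family of free terms. As usual, the coefficients are required to decay so fast that the series converge uniformly in the supremum norm, and with all derivatives on bounded sets in every Sobolev norm. Given terms $w_1,\dots,w_N$, a radius $R$ and $\pi\in\mathcal P$, consider the \emph{thickened equation}
\begin{equation}\label{thick}
\mu(z)=\pi(z)+\sum_{j=1}^N\tau_jw_j(z),\qquad\tau\in\R^N,\quad|\tau|\le R .
\end{equation}
Its right hand side vanishes when a spinor does, so \ref{nonzero} remains valid for it. Its solutions are smooth modulo gauge.

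\begin{prop}\label{compact}
Solutions of \eqref{thick} exist at only finitely many levels. A sequence of solutions at level $\ell$ has a subsequence which, after bundle isomorphisms on the complement of a finite set, converges there locally uniformly to a solution at a level $\ell'\ge\ell$. If $\ell'=\ell$, it converges smoothly on $X$.
\end{prop}

\begin{proof}
Write $\Phi=(\Phi_1,\Phi_2)$. The right hand side of \eqref{thick} is uniformly bounded. Pair the Weitzenb\"ock formula with $|\Phi|^{2j}\Phi$ and use \ref{algebra} to get
\[
\int|\Phi|^{2j}\big(|\nabla\Phi|^2+\varepsilon|\Phi|^4\big)\le C\int|\Phi|^{2j}\big(|\Phi|^2+(2j+1)|\nabla\Phi|\big).
\]
Absorbing the gradient term bounds $\Phi$ in $L^p$ for every finite $p$, independently of the level. The same then holds for $F_A^+$, and $a$ is bounded in $L^p_1$. The Chern-Weil formula
\[\|F_A^-\|^2-\|F_A^+\|^2=-8\pi^2(\ell+e^2/4)\]
bounds both $\ell$ and the energy.

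We now use Uhlenbeck's argument for connections with $F^+$ bounded in $L^p$; compare \cite{K}. Pass to a subsequence whose energy concentrates at only finitely many points. Away from these, Coulomb gauges \cite{U1} give local $L^p_1$-bounds for $A$, and then for $\Phi$. The limiting connection has finite energy, so it extends over the points on a bundle with the same determinant \cite{U2}. It is of class $L^p_1$ because its self-dual curvature lies in $L^p$. Since $|F_A^+|^2$ does not concentrate, the lost energy is $8\pi^2(\ell'-\ell)$. In particular, $\ell'=\ell$ only if there is no concentration.

It remains to see that the terms pass to the limit. We claim that every field converges locally uniformly off the finite set. Only the operation $G_i$ needs comment. If $v_n$ converges in this sense and is uniformly bounded, then $u_n=G_iv_n$ is uniformly bounded and has bounded Dirichlet energy. By local elliptic estimates, a subsequence converges to a bounded solution of $(1+\nabla^*\nabla)u=v$ off the finite set, with finite Dirichlet energy. Points have capacity zero, so the equation holds weakly on $X$. Hence $u=G_iv$, which proves the claim.

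The norms occurring in terms converge by dominated convergence. So the limit solves \eqref{thick} off the finite set, and weakly on $X$ by the $L^p$-bounds. Bootstrapping gives the remaining statements.
\end{proof}

Let $\mathcal U$ be the union over all levels of the gauge classes of solutions $(z,\tau)$, with this notion of convergence. It is obtained from the usual Uhlenbeck compactification \cite[4.4]{DK} by forgetting the bubble points. The limiting solution is unique up to gauge, so the quotient is Hausdorff, and $\mathcal U$ is a compact metrizable $T$-space. The solutions of level at least $\ell$ form a closed subset.

Put $U=\{|\tau|<R\}\subset\mathcal U$, and let $\Sigma\subset U$ be the set of split solutions. The curvature bounds allow only finitely many splittings, and abelian solutions do not bubble. So $\Sigma$ is a finite disjoint union of closed sets $V$, one for each splitting. These sets do not depend on $\pi$.

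Put
\[k=\tfrac12\big(d(c)+d(c')\big),\qquad n=k-\delta\cdot e .\]
By \ref{span} and the Sard-Smale theorem, for generic $\pi$ the free solutions are cut out transversely at all levels. The anti-self-duality complex has index $-2e^2-8\ell-3(1+b)$. The operator $d^+$ on coclosed forms has index $-b$. With $\iota(x)=(x^2-\sigma)/8$, the two Dirac operators have total complex index
\[2\iota(c)+2\iota(c')+e^2-\delta\cdot e+2\ell .\]
Since $d(x)=2\iota(x)-1-b$, the free solutions of level $\ell$ modulo $T$ form a manifold of dimension $\nu-4\ell$, where
\[\nu=N+2k+2n-1 .\]
The determinant line of the anti-self-duality operator on a $U(2)$-bundle has a gauge invariant orientation \cite{D}. The other operators contribute complex or constant factors. This orients the determinant line of the linearized equation over all configurations of level zero, including the split ones. We are thus in the situation of Section 2, with $Q_0$ the free part of level zero.

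Let's look more closely at the split solutions. For a given splitting, the split configurations modulo $\mathcal G$ and $T$ form a Hilbert manifold $\mathcal C$. It is the product of two affine spaces of one-forms with the projective spaces of the two spinors, so $\mathcal C\simeq\C P^\infty\times\C P^\infty$. In type I the class $\lambda$ descends to $\mathcal C$. There it is, up to sign, the sum of the two hyperplane classes. The map $\mu$ restricts to a Fredholm section over $\mathcal C$, with compact zero set $Z$.

\begin{lem}\label{product}
For $r$ outside a countable set, the fundamental class of this section is
\[\pm\SW(x)\,\SW(y)\,[\C P^{d(x)/2}\times\C P^{d(y)/2}]\in H_{d(x)+d(y)}(\mathcal C).\]
In particular it vanishes unless both $x$ and $y$ are basic.
\end{lem}

\begin{proof}
Let $\phi_1,\phi_2$ be the two abelian spinors and $a_1,a_2$ their connection forms. With $q(\phi)=(\phi\phi^*)_0$, the curvature equations read
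\[
d^+a_i=\sum_jM_{ij}\,q(\phi_j)+\eta_i,\qquad M=\frac12\begin{pmatrix}1&\mp1\\ \mp1&2\end{pmatrix}.
\]
The upper sign belongs to type I. The form $\eta_1$ is fixed, and $\eta_2$ is a fixed form minus $r\omega$. If $\Pi$ denotes harmonic projection, every solution satisfies $\Pi q(\phi_i)=-(M^{-1}\Pi\eta)_i$. The second column of $M^{-1}$ has no zero entry. So after excluding countably many $r$, both components of $M^{-1}\Pi\eta$ are nonzero for all splittings.

Deform $M$ linearly to the identity, keeping $M^{-1}\eta$ constant. Neither spinor can vanish during the deformation. The matrices stay positive definite, so the Weitzenb\"ock estimates of \ref{compact} hold uniformly and the zero set stays compact. At the end we have the product of two Seiberg-Witten equations.
\end{proof}

The proper map $\tau$ from $U$ to the open ball defines a Thom class $\vartheta\in H^N_{T,c}(U)$. Its restriction to $V$ comes from a class in $H^N_c(V/T)$ supported on $Z=\{\tau=0\}$. Let $V'\subset V/T$ be the open set of points at which the abelian thickened equation is transverse. It is an oriented manifold of dimension $N+d(x)+d(y)$.

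\begin{lem}\label{kill}
The terms $w_j$ and the radius $R$ can be chosen so that the following hold for every splitting.
\begin{enumerate}
\item The set $Z$ lies in $V'$. The class $\vartheta|_V$ comes from a class in $H^N_c(V')$ whose Poincar\'e dual maps to the fundamental class in \ref{product}.
\item If $x$ or $y$ is not basic, then $\vartheta|_V=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Only the finitely many splittings with $Z\neq\emptyset$ matter, and these do not depend on the thickening. By \ref{span} and compactness, finitely many terms $w$ give transversality along $Z$. A small regular value $\tau_0$ of $\tau$ then cuts out a closed oriented manifold $Y\subset V'$, which represents the fundamental class and is dual to $\vartheta$. This persists when terms are added or $R$ is increased, and it proves (1).

In case (2), the cycle $Y$ bounds a rational chain in $\mathcal C$ by \ref{product}. We may assume that the chain is carried by a compact polyhedron $K\supset Y$ of smooth configurations. It suffices to push $K$ into $V'$, relative to $Y$, for some larger thickening.

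By \ref{span}, finitely many terms $u_j$ span the invariant subbundle at every point of $X$, for every $z\in K$. Hence
\[\mu(z)-\tau_0\cdot w(z)=\sum_jf_j(z)\,u_j(z)\]
with smooth real functions $f_j(z)$ on $X$ which depend continuously on $z\in K$ and vanish for $z\in Y$. With these coefficients frozen, each $z\in K$ is a zero of the Fredholm section $\mu-\tau_0\cdot w-\sum f_j(z)u_j$. Add finitely many terms which span the cokernels of this compact family of linearizations.

Now approximate the $f_j(z)$ in a high Sobolev norm by functions from one finite dimensional space, keeping them zero on $Y$. Add the terms $fu_j$, for $f$ in a basis of that space. The approximation changes the sections arbitrarily little in $C^1$ near $K$. So the implicit function theorem moves $K$, relative to $Y$, into the transverse solutions of the enlarged thickened equation. Finally, take $R$ larger than $|\tau|$ on the resulting compact set.
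\end{proof}

\begin{prop}\label{key}
Suppose that
\begin{enumerate}
\item no two basic classes differ by $2(\delta-e)$, and
\item whenever $\xi\neq0$ and both $c+2\xi$ and $c'-2\xi$ are basic, either $\xi^2+e\cdot\xi<0$ or $d(c+2\xi)+d(c'-2\xi)<d(c)+d(c')$.
\end{enumerate}
Then $2\,\delta\cdot e\ge d(c)+d(c')$.
\end{prop}

\begin{proof}
Otherwise $n\ge1$. Choose the thickening as in \ref{kill}, then a generic $\pi$, and apply \ref{sum} to
\[\alpha=\vartheta\,\lambda^k m^{n-1}\in H^{\nu-1}_{T,c}(U).\]
By \ref{kill}, this class restricts to zero on $V$ unless $x$ and $y$ are both basic. Hypothesis (1) thus disposes of type II. Consider a splitting of type I with $\xi\ne0$ and both classes basic. Its level is nonnegative, so \eqref{typeI} and hypothesis (2) give $d(x)+d(y)<2k$. Then $\vartheta\lambda^k$ comes from $H_c^{N+2k}(V')$, which vanishes for dimension reasons.

There remains the splitting $\xi=0$, which has level zero. Level zero is open in $U$ and carries its usual topology. Here $\vartheta\lambda^k$ has top degree on $V'$, so it is a combination of point classes. By \ref{product}, the coefficients add up to
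\begin{equation}\label{total}
\pm\binom{k}{d(c)/2}\SW(c)\,\SW(c')\ne0 .
\end{equation}

At a point of $V'$, the linearized equation is the sum of its $C_\I$-invariant part, which is surjective, and a normal part. The normal part involves the off-diagonal component of $A$ and the two missing spinor components. On each of these, $C_\I$ acts through $m$ or $m^{-1}$. Give them the complex structure for which it acts through $m$. The complex index of the normal part is
\[-e^2-(1+b)+\iota(c-2e)+\iota(c'+2e)=n .\]
The Kuranishi model at this point therefore has the form required in \ref{local}. The sign in that lemma is the same at all points of $V'$. Indeed, both orientations come from trivializations of the same determinant line over the connected space $\mathcal C$. So the only residue which can be nonzero equals \eqref{total} up to sign, contradicting \ref{sum}.
\end{proof}

\begin{proof}[Proof of \ref{CS}]
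The set of basic classes is finite. Among those with maximal $d$, choose an extreme point $c$ of their convex hull, and put $c'=c$. Then hypothesis (2) of \ref{key} holds for all $e$, and hypothesis (1) holds for all but finitely many. Since $\delta=0$, we get $d(c)\le0$. So every basic class lies on the quadric $x^2=2\chi+3\sigma$.

Next let $c,c'$ be the ends of an edge of the convex hull of all basic classes. We claim that $\delta^2\ge0$. Suppose not, and write $\delta=j\delta_0$ with $\delta_0$ primitive and $j\ge1$. By unimodularity there is an $e$ with $e\cdot\delta=-j$. Adding a class orthogonal to $\delta$, we can arrange hypothesis (1).

Two basic classes with sum $c+c'$ must lie on the edge. The line through the edge meets the quadric only in $c$ and $c'$, because $\delta^2\neq0$. So the only class to be tested in (2) is $\xi=-\delta$. For it,
\[\xi^2+e\cdot\xi=j^2\delta_0^2+j<0,\]
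since $\delta^2\ne-1$ by assumption. Now \ref{key} gives $-j\ge0$, which is absurd. This proves the claim.

For a vertex $c$ and an adjacent vertex $c'$, we get $c\cdot c'=c^2-2\delta^2\le c^2$. A linear function on a polytope which does not increase along any edge leaving a vertex has its maximum there. So $c\cdot x\le2\chi+3\sigma$ for all $x$ in the convex hull. By linearity the same holds when $c$ is any point of the hull. The set of basic classes is symmetric under $x\mapsto-x$, and the theorem follows.
\end{proof}

\section{Homotopy K3 surfaces}

For a homotopy K3 surface, $2\chi+3\sigma=0$ and characteristic classes are divisible by two. Charge conjugation gives $\SW(-c)=\SW(c)$. So \ref{CS} shows that (1) implies (2) in \ref{main}. For the converse we need a region of the K3 surface which sees a maximal isotropic lattice all at once.

\begin{lem}\label{Kummer}
The K3 surface $S$ contains a copy of $S^1\times H$, with $H$ a handlebody of genus three, whose complement is simply connected. The map $v\mapsto S^1\times v$ identifies $H_1(H;\Z)$ with a primitive isotropic sublattice of $H_2(S;\Z)$.
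\end{lem}

\begin{proof}
View $S$ as the resolution of $T^4/\pm1$, with coordinates $x_0,\dots,x_3\in\R/\Z$. Let $\Theta\subset T^3$ be the union of the three coordinate circles through $(\frac14,\frac14,\frac14)$. It is disjoint from $-\Theta$. So for a thin neighbourhood $H$ of $\Theta$, the product $S^1\times H$ embeds in $S$. The lattice in question is isotropic, since loops in $H$ can be made disjoint.

For $i=1,2,3$, the torus $\{x_0=x_i=0\}$ gives a sphere in $S$. This sphere meets $S^1\times\Theta$ in just one point, transversely, on the $i$-th of its three sheets. So the three tori have dual classes and span a primitive sublattice. The fundamental group of the complement is normally generated by the meridians of the sheets, and the spheres kill these.
\end{proof}

Write $H=P\times[0,1]\subset\R^3$ with $P$ planar. For a null-homotopic knot $K\subset H$, let $H_K$ be the result of $+1$-surgery on $K$, and put
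\[X_K=(S\setminus S^1\times H)\cup S^1\times H_K .\]
The inclusion of the exterior of $K$ extends to a degree one map $H_K\to H$, and hence gives a degree one map $X_K\to S$. The same applies to surgery on any link with null-homotopic components.

Suppose $K$ is unknotted in $\R^3$. By \ref{Kummer}, the group $\pi_1(X_K)$ is the quotient of $\pi_1(H_K)$ by the normal closure of $\pi_1(\partial H)$. This is a quotient of the fundamental group of $+1$-surgery on $K\subset S^3$, so it is trivial. The Euler characteristic is unchanged, so the degree one map is an isometry on second homology. By Freedman's theorem, $X_K$ is homeomorphic to $S$.

For any of these surgered manifolds $X$, let $\mathcal S(X)\in\Z[H_2(S)]$ be the image of $\sum_c\SW_X(c)\,\mathrm{PD}(c)$ under the degree one map. Thus $\mathcal S(S)=1$. Write $t_v$ for the group element $[S^1\times v]$. We use two gluing formulas, for closed manifolds with $b_+>1$.
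\begin{itemize}
\item[(a)] (Morgan, Mrowka and Szab\'o \cite{MMS}.) Fill the exterior of a torus of square zero with $T^2\times D^2$, and sum the invariants over all $spin^c$-structures with a given restriction to the exterior. For suitable homology orientations, the sum depends linearly on the class of the curve killed by the filling.
\item[(b)] (Taubes \cite{T2}.) Let $M$ be the exterior of two disjoint tori of square zero, with a real two-dimensional cohomology class which is nonzero on both boundary components. Then $M$ has a relative invariant, a series in $H_2(M)$. Suppose $M$ is closed up in such a way that the class extends. If the two boundary components are glued together, the invariant of the closed manifold is the image of the relative one. If they are filled in, this image is divided by $t-t^{-1}$ for each core torus $t$.
\end{itemize}

\begin{prop}\label{skein}
Let $K\subset H$ be null-homotopic and unknotted in $\R^3$, and let $0\ne v\in H_1(H;\Z)$. There are knots $K_+,K_-$ with the same two properties such that
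\[\mathcal S(X_{K_\pm})=\mathcal S(X_K)\pm(t_v-t_v^{-1})^2 .\]
\end{prop}

\begin{proof}
Push $K$ into the lower half of $P\times[0,1]$. In the upper half choose a knot representing $v$ which is unknotted in $\R^3$; a descending diagram on $P$ will do. Form the connected sum of $K$ with an untwisted Whitehead double of this knot, with a clasp of either sign. Both resulting knots are null-homotopic in $H$ and unknotted in $\R^3$. They arise by $\pm1$-surgery on a small circle $\gamma$ around the clasp from the unclasped knot, which is isotopic to $K$. The circle $\gamma$ bounds a disc meeting the knot in two points of opposite sign.

Let $X_0$ be obtained by using $0$-surgery on $\gamma$ instead. It has $b_+=4$. Apply (a) to the torus $S^1\times\gamma$. All tori in the boundary of its neighbourhood map to zero in $H_2(S)$. So the two new knots have invariants $\mathcal S(X_K)\pm\mathcal S(X_0)$.

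To compute $\mathcal S(X_0)$, we use Hoste's description of such $0$-surgeries \cite{Ho}, as in \cite{FS}. The twice punctured disc caps off to an annulus joining two meridians of the knot. A neighbourhood of this annulus and of the boundary torus of the knot exterior is a pair of pants times a meridian. The $+1$-filling of the knot meets the meridian once, and so turns this piece into $T^2\times[0,1]$. Its complement is the exterior in $H$ of the link $K'\cup K''$ obtained by the oriented resolution of the clasp. The components of this link represent $v$ and $-v$.

Thus $X_0$ arises from the exterior $M\subset S$ of $S^1\times K'$ and $S^1\times K''$ by gluing the two boundary components together. The map $X_0\to S$ restricts on $M$ to the inclusion, up to homotopy, because $H$ is aspherical. A class on $S$ which is nonzero on $S^1\times v$ therefore provides the class required in (b), for both $S$ and $X_0$. Comparing the two ways of closing up $M$ gives
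\[\mathcal S(X_0)=\pm(t_v-t_v^{-1})^2\,\mathcal S(S)=\pm(t_v-t_v^{-1})^2 .\]
Name the two knots $K_+$ and $K_-$ accordingly.
\end{proof}

\begin{proof}[Proof of \ref{main}]
It remains to show that (2) implies (1). An isotropic sublattice of $\Lambda$ lies in a primitive one of rank three, and all of these are equivalent under isometries of $\Lambda$. So we may take $I$ to be the lattice of \ref{Kummer}. Start with a trivial knot, for which $X_K=S$. For each pair $\pm v\neq0$, apply \ref{skein} $|f(2v)|$ times, with the sign of $f(2v)$. The resulting homotopy K3 surface has
\[\mathcal S=1+\sum_{\pm v}f(2v)\,(t_v^2-2+t_v^{-2}).\qedhere\]
\end{proof}

Forgetting the circle action, the stable cohomotopy invariant of a class of square zero is $\SW_X(c)$ times the Hopf map \cite{B}. Together with \cite{MS} this gives:

\begin{cor}
A finite subset $B\subset\Lambda$ is the set of classes on some homotopy K3 surface whose nonequivariant monopole class is the Hopf map $\eta\in\pi_1^{st}(S^0)$ if and only if $0\in B$, $B=-B$, and $B\subset2I$ for a totally isotropic sublattice $I$. \qed
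\end{cor}

\end{document}
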